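\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\lvF}{{\mathbb F}}
\newcommand{\lvQ}{{\mathbb Q}}
\newcommand{\lvZ}{{\mathbb Z}}
\newcommand{\clL}{{\mathcal L}}
\newcommand{\clO}{{\mathcal O}}
\newcommand{\clS}{{\mathcal S}}
\newcommand{\clT}{{\mathcal T}}
\newcommand{\clX}{{\mathcal X}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\HH}{{\rm H}}
\newcommand{\HT}{{\rm HT}}
\newcommand{\dv}{{\rm div}}
\newcommand{\hra}{\hookrightarrow}
\newcommand{\oli}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\claim}[1]{\medskip\noindent{\it Claim #1.\/}}
\newcommand{\pfclaim}[1]{\smallskip\noindent{\it Proof of Claim #1\/}:}
\newcommand{\pfof}[1]{\bigskip\noindent\textbf{Proof of #1: }}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title{The absolute pro-$p$ Hom-form of the birational anabelian conjecture}
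\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We establish an absolute pro-$p$ Hom-form of the birational anabelian
conjecture over every field with a discrete valuation of mixed
characteristic $(0,p)$. No compatibility with the Galois groups of the
base fields is assumed. In particular, all open homomorphisms between
maximal pro-$p$ Galois groups of $p$-adic function fields containing
$\mu_p$ come from field embeddings. We also characterize the
homomorphisms, open or not, which come from non-constant
places.\footnote{{\it 2020 Mathematics Subject Classification.}
Primary 12F10, 14G32; Secondary 11S20, 14F30, 14H30.}
\end{abstract}

\section{Introduction}
\subsection{Relative and absolute anabelian geometry}

The birational part of Grothendieck's anabelian conjecture \cite{G}
predicts that open homomorphisms between the Galois groups of suitable
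function fields come from embeddings of the fields. In the
{\it relative\/} form of the problem, both fields are defined over one
base field $k$, and the homomorphism has to commute with the projections
to $G_k$. In the {\it absolute\/} form, only the profinite groups are
given. Over a $p$-adic field the gap between the two is serious, because
$G_k$ has automorphisms which do not come from field automorphisms.

Over sub-$p$-adic fields, the relative Hom-form for geometrically
pro-$p$ Galois groups is due to Mochizuki \cite[Theorem 16.5]{M1} in
transcendence degree one, and to Corry and Pop \cite{CP} in general.
For curves, the relative Isom-form is known over generalized
sub-$p$-adic fields \cite{M2}, and in genus zero over a still larger
class of valued fields \cite{Ts}. The absolute results known to us for
curves and function fields over $p$-adic fields concern isomorphisms.
They use the full profinite groups \cite{M3}, \cite{MT}, or else treat
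genus zero curves in the pro-$p$ setting under a hypothesis on
decomposition groups \cite{Ts}. Over other base fields, recent preprints
prove the Hom-form for solvably closed extensions of number fields
\cite{O1}, and the Bogomolov--Pop Isom-form in transcendence degree at
least two over algebraically closed fields \cite{O2}.

Here we remove the compatibility with $G_k$ from the theorem of Corry
and Pop. At the same time we enlarge the class of base fields, allow
arbitrary target fields, and treat homomorphisms which are not open.

\subsection{Statement of the Theorems}

Fix a prime $p$. All fields other than residue fields have
characteristic zero, function fields have positive transcendence
degree, and homomorphisms of profinite groups are continuous. We write
$G_K$ for the absolute Galois group of $K$, $G_K(p)$ for its maximal
pro-$p$ quotient, and $\chi_K$ for the $p$-adic cyclotomic character.

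Call a field {\it admissible\/} if it has a discrete valuation (of rank
one) with residue characteristic $p$. This property passes to subfields
and to finitely generated extensions, so sub-$p$-adic and generalized
sub-$p$-adic fields are admissible. Throughout, $L|l$ is a regular
function field over an admissible field, and
$\Delta_L:=\ker(G_L\to G_l)$.

Further, $\wt K|K$ is a {\it $p$-closed\/} Galois extension, i.e.,
$\mu_p\subset\wt K$ and every element of $\wt K$ is a $p$-th power in
$\wt K$. We set $\Gamma_{K'}:=\Gal(\wt K|K')$ for
$K\subseteq K'\subseteq\wt K$. Thus $\Gamma_K$ may be $G_K$, or $G_K(p)$
if $\mu_p\subset K$, or the geometrically pro-$p$ Galois group $\Pi_K$
of a regular function field $K|k$ considered in \cite{CP}. A place
$\iota:\wt K\to\oli L\cup\{\infty\}$ {\it defines\/} a homomorphism
$\Phi:G_L\to\Gamma_K$ if
$$
\iota\circ\Phi(\sigma)=\sigma\circ\iota,\qquad\sigma\in G_L,
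$$
and it is {\it non-constant\/} if it takes a value outside
$\oli l\cup\{\infty\}$.

\begin{thm}\label{main}
Suppose that $K$ is Hilbertian, for instance a function field over an
arbitrary field. Then every open homomorphism $\Phi:G_L\to\Gamma_K$
with $\Phi(\Delta_L)\neq1$ is defined by a unique field embedding
$\wt K\hra\oli L$.
\end{thm}

\begin{thm}\label{places}
Let $K$ be arbitrary. A homomorphism $\Phi:G_L\to\Gamma_K$ is defined
by a non-constant place if and only if $\chi_K\circ\Phi=\chi_L$ and the
Sylow $p$-subgroups of $\Phi(\Delta_L)$ are non-abelian. The place is
then unique.
\end{thm}

For function fields over $p$-adic fields, openness is the only
condition left.

\begin{cor}\label{padic}
Let $K$ and $L$ be finitely generated transcendental extensions of
$\lvQ_p$, and let $\wt K|K$, $\wt L|L$ be $p$-closed Galois extensions.
Then the embeddings $\wt K\hra\wt L$ which map $K$ into $L$ correspond
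bijectively to the open homomorphisms $\Gal(\wt L|L)\to\Gal(\wt K|K)$.
In particular, if $K$ and $L$ contain $\mu_p$, then
$$
{\rm Hom}(K,L)\ \cong\
{\rm Hom}^{\rm open}\big(G_L(p),G_K(p)\big)\big/\,{\rm Inn}\,G_K(p).
$$
\end{cor}

The theorem of \cite{CP} is the sub-$p$-adic case of the following.

\begin{cor}\label{relative}
If $K|k$ and $L|k$ are regular function fields over an admissible field,
then every open $G_k$-homomorphism $\Pi_L\to\Pi_K$ is defined by a
unique $\oli k$-embedding $\wt K\hra\wt L$.
\end{cor}

We add three comments. First, the hypothesis $\Phi(\Delta_L)\ne1$ in
Theorem~\ref{main} is needed. If $l$ is complete with residue field
$\lvF_p(u)$, then $G_l$ has an unramified quotient which is free
pro-$p$ of infinite rank. This quotient maps onto $G_K(p)$ for
$K=\lvQ(\mu_p)(t)$, and the resulting $\Phi$ does not respect the
cyclotomic characters. Second, Theorem~\ref{main} fails over
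$\lvQ_r(\mu_p)$ for every prime $r\neq p$, and over
$\lvQ_p(\mu_p)((u))$; see Proposition~\ref{counter}. We do not treat
non-discrete valuations of rank one, nor the group $G_K(p)$ when
$\mu_p\not\subset K$.

Third, the proof does not use the theorems of \cite{M1} or \cite{CP},
but it borrows ideas from both. Working over a $p$-adic field with
imperfect residue field, and recovering a point of a curve from the
Hodge--Tate map, is Mochizuki's method; see also \cite{Fa}. That method
needs $\Phi$ to respect Hodge--Tate structures, which is not known in
advance in the absolute setting. We therefore first recover addition
from the Steinberg relation, using the differentials of roots of unity
(cf.\ Fontaine \cite{Fo}) as a second direction next to the geometric
one. The passage from lines to addition is a variant of the projective
geometry arguments of \cite{BT}, \cite{CP}, \cite{P}; for the
appearance of places, compare \cite{BRT}, \cite{CV}.

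\section{Proof of Theorems \ref{main} and \ref{places}}

The argument is divided into four parts, stated precisely below.
\begin{enumerate}
\item[i)] Over a suitable complete field with imperfect residue field,
a homomorphism respecting the cyclotomic characters is degenerate or
is defined by a place.
\item[ii)] A non-constant place defining $\Phi$ is unique, and it may be
constructed after extending $l$ and $L$.
\item[iii)] For function fields of curves, two conditions on $\Phi$
exclude degeneracy and force the place from i) to be algebraic.
\item[iv)] Both theorems reduce to iii).
\end{enumerate}

We set $q:=p^2$, and begin by collecting four facts.

\medskip
a) {\it Kummer theory.} The field $\wt K$ has no non-trivial Galois
$p$-extensions. Hence $\HH^1(\Gamma_{K'},\mu_{p^n})=K'^\times\!/p^n$,
and $\HH^2(\Gamma_{K'},\mu_{p^n}^{\otimes2})$ injects into
$\HH^2(G_{K'},\mu_{p^n}^{\otimes2})$. In particular, the classes of $g$
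and $1-g$ have cup product zero already on $\Gamma_{K'}$. For any field
$E$, the cup product gives an isomorphism
$K_2(E)/p^n\cong\HH^2(G_E,\mu_{p^n}^{\otimes2})$ by \cite{MS}.

\medskip
b) {\it Rigid elements.} Let $\omega$ be a homomorphism from $E^\times$
to a torsion-free abelian group, such that
$\omega(1-g)\in\{0,\omega(g)\}$ whenever $\omega(g)\neq0$. Then
$\omega$ vanishes on the units of a (possibly trivial) valuation of
$E$. Indeed, $\ker\omega$ contains $-1$, and all elements outside
$\ker\omega$ are rigid with respect to it. By \cite[Theorem 2.16]{AEJ},
there is a valuation whose units lie in a group containing $\ker\omega$
with index at most $2$. The index is $1$ by torsion-freeness.

\medskip
c) {\it Inertia.} Let $L=l(X)$ for a smooth projective curve $X$, let
$\Phi:G_L\to\Gamma_K$ be a homomorphism, and put
$\psi:=(\chi_K\circ\Phi)/\chi_L$. Let $I_x\subset D_x\subset G_L$ be
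inertia and decomposition groups of a closed point $x$. The group $D_x$
acts on the pro-$p$ part of the procyclic group $I_x$ through $\chi_L$,
and $\chi_L(D_x)$ is infinite because $l$ is admissible. So every
homomorphism from $D_x$ to a torsion-free abelian pro-$p$ group kills
$I_x$.

{\it If $\mu_q\subset K$ and $p$ divides the order of $\Phi(I_x)$, then
$\psi$ is trivial on an open subgroup of $D_x$.} Indeed,
$\chi_K\circ\Phi$ kills $I_x$ by the above, and the fixed field of
$\Phi(I_x)$ has an element $g$ which is not a $p$-th power there. The
Kummer cocycle of $g$ gives a non-zero homomorphism
$I_x\to\lvZ_p(\chi_K\circ\Phi)$ which is equivariant for the stabilizer
of $g$ in $D_x$. Thus $\psi$ is trivial on this stabilizer.

\medskip
d) {\it The Fermat curve.} Let $Y$ be the projective curve
$x^q+y^q=1$, embedded in its Jacobian $J$ by means of the point
$(0,1)$. Let $T$ be the $p$-adic Tate module of $J$, and
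$A:=\mu_q\times\mu_q$. It is classical that the forms
$$
\alpha_{ij}=x^{i-1}y^{j-q}\,dx,\qquad i,j\geq1,\quad i+j<q,
$$
are a basis of the regular differentials, and that each character of
$A$ occurs at most once in $T\otimes\oli\lvQ_p$. Hence
$G_{\lvQ(\mu_q)}$ acts on $T$ through an abelian group, and $J$ has
complex multiplication. In particular $J$ has good reduction
everywhere over some number field \cite{ST}.

Let $Y_1\to Y$ be the pull-back of multiplication by $p$ on $J$. Over
$\oli\lvQ$, the curve $Y_1$ is a Galois cover of the line with
coordinate $t=x^q$, branched over $0,1,\infty$, whose group $H$ is a
$p$-group. So $H$ has two generators, and its Frattini quotient
corresponds to $t^{1/p}$ and $(1-t)^{1/p}$. It contains $J[p]$, of rank
$(q-1)(q-2)>2$, and is therefore non-abelian. The group
$G_{\lvQ(\mu_q)}$ acts trivially on the Frattini quotient, so it acts
on $H$ through a $p$-group. Thus there is a finite Galois $p$-extension
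$F|\lvQ(\mu_q)$ over which all elements of $H$ and of $J[q]$ are
defined. It follows that $F\subset\wt K$, and that $J(\wt K)$ contains
$J[p^\infty]$ and is $p$-divisible. So each $P\in Y(\wt K)$ has a
Kummer class $c_P\in\HH^1(\Gamma_{K(P)},T)$.

Call a closed subgroup $N\subseteq\Gamma_K$ {\it non-rigid\/} if its
fixed field $E$ contains an element $g\neq0,1$ such that $g$ and $1-g$
are linearly independent in $E^\times\!/p$.

{\it If $N\subseteq\Gamma_{KF}$ is non-rigid, there are $\sigma\in N$
and $P\in Y(\wt K)$ such that $\sigma$ fixes $P$, acts trivially on $T$,
and $c_P(\sigma)\neq0$.} Indeed, the fibre of $Y_1$ over $t=g$ gives a
homomorphism $N\to H$. It is onto the Frattini quotient, hence onto $H$.
Let $\sigma\in N$ be a commutator with non-trivial image, and let $P$
lie over $g$. As a commutator, $\sigma$ fixes $P$ and acts trivially on
$T$. It moves the points of $Y_1$ over $P$, so $c_P(\sigma)\neq0$.

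\pfof{i)}
In this part $l$ is complete, with algebraically closed residue field
$\kappa$, and $W:=W(\kappa)$. Let $M$ be the completion of $l(z)$ for the
Gauss valuation, and $\mathbf M$ the completion of $\oli M$. The
derivation $\partial=d/dz$ extends continuously to $M$, and then to
$\oli M$. Expansion in two-sided Laurent series shows that its kernel on
$M$ is $l$, so its kernel on $\oli M$ is $\oli l$.

Call a finite extension $M'|M$ {\it standard\/} if a uniformizer of
$l':=M'\cap\oli l$ is a uniformizer of $M'$. By Epp's theorem \cite{E},
every finite extension of $M$ lies in a standard one. If $M'$ is
standard, then
$\clO_{M'\oli l}=\clO_{M'}\otimes_{\clO_{l'}}\clO_{\oli l}$, and every
element of $M'\oli l$ is a constant times a unit. Choosing $B$ with
$p^B\partial\clO_{M'}\subseteq\clO_{M'}$, we see that
$p^B\partial f/f$ is integral for all $f\in(M'\oli l)^\times$. With
$\Delta_{M'}:=G_{M'\oli l}$, we obtain a $\lvZ_p$-linear map
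$$
\delta:\HH^1(\Delta_{M'},\lvZ_p(1))=\varprojlim\,(M'\oli l)^\times\!/p^n
\to p^{-B}\clO_{\mathbf M},\qquad(f_n)\mapsto\lim\partial f_n/f_n .
$$
It is compatible with enlarging $M'$ and with the action of $G_M$.

Now let $\Phi:G_M\to\Gamma_K$ satisfy $\chi_K\circ\Phi=\chi_M$. We
identify the groups $\mu_{p^\infty}$ of $\wt K$ and $\oli M$ by any
isomorphism; it is $G_M$-equivariant. If
$\Phi(G_{M'})\subseteq\Gamma_{K'}$, pulling back Kummer classes gives
$\varphi:K'^\times\to\varprojlim M'^\times\!/p^n$, and $\varphi$
preserves the $p$-power roots of unity. The maps $\delta\circ\varphi$
combine to a homomorphism
$$
\omega:\wt K^\times\to(\oli M,+),\qquad
\omega(\Phi(\sigma)g)=\sigma\,\omega(g)\quad(\sigma\in G_M).
$$
Assertion i) is the following: {\it either $\omega$ vanishes on the
units of some valuation of $\wt K$, or $\Phi$ is defined by a place
$\wt K\to\oli M\cup\{\infty\}$.}

\smallskip
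We first isolate the algebra involved. Let $E$ and $\Omega$ be fields,
and let $w:E^\times\to\Omega\oplus\Omega$ be a homomorphism such that
$w(x)$ and $w(1-x)$ are linearly dependent for all $x\neq0,1$. For
$w(x)\neq0$, write $w(1-x)=a(x)w(x)$ and put
$$
r(x):=\frac{a(x)}{a(x)-1}\in(\Omega\cup\{\infty\})\setminus\{1\}.
$$
Let $S$ be the set of $x$ with $w(x)\neq0$ and $r(x)\neq0,\infty$.

\claim1 If $w(S)$ contains two linearly independent vectors, then $r$
extends to a place $\iota:E\to\Omega\cup\{\infty\}$.

\pfclaim1 The definition gives $r(1/x)=1/r(x)$, and $r(1-x)=1-r(x)$
when both sides are defined. Also, if $f$, $g$, $f+g$ are non-zero,
their images under $w$ lie on an affine line. We show that for $w(x)$
and $w(y)$ independent,
$$
r(xy)=r(x)r(y)\quad\hbox{unless }\{r(x),r(y)\}=\{0,\infty\}.
\leqno{\indent(\dag)}
$$
Let $a,b,c$ be the values of $a(\cdot)$ at $x,y,xy$. Since
$1-xy=(1-x)+x(1-y)$, the points with coordinates $(c,c)$, $(a,0)$,
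$(1,b)$ in the basis $w(x),w(y)$ are collinear. So $c(a+b-1)=ab$. If
$a+b=1$, this forces $\{a,b\}=\{0,1\}$, the excluded case. Otherwise
$c=ab/(a+b-1)$ and $c-1=(a-1)(b-1)/(a+b-1)$, which gives $(\dag)$.

Let $s_1,s_2\in S$ have independent images. By $(\dag)$, all
$s_1^is_2^j$ with $i,j\geq1$ lie in $S$, so $w(S)$ is Zariski dense in
the plane. Put $\iota(0):=0$, and for $x\in E^\times$ put
$$
\iota(x):=r(xs)/r(s),\qquad s\in S,\quad w(s)\notin\Omega\,w(x).
$$
For $s'\in S$ with $w(s')$ in general position, $(\dag)$ gives
$r(xs)r(s')=r(xss')=r(xs')r(s)$. So $\iota$ is well defined. It extends
$r$ by $(\dag)$. Applying $(\dag)$ to $xs$ and $ys'$ for general $s,s'$
shows that $\iota(xy)=\iota(x)\iota(y)$ unless
$\{\iota(x),\iota(y)\}=\{0,\infty\}$. Hence also
$\iota(1/x)=1/\iota(x)$.

Next we prove $\iota(1-x)=1-\iota(x)$. This is known if $w(x)$ and
$w(1-x)$ are both non-zero. Suppose that exactly one is zero, say
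$w(1-x)$, so that $\iota(x)=0$. Take $s\in S$ with $w(s)$ independent of
$w(x)$, and consider $1-(1-x)s=(1-s)+xs$. The vectors $w(1-(1-x)s)$ and
$w(1-s)$ lie on the line $\Omega\,w(s)$, and $w(xs)$ does not. By
collinearity the first two are equal. Hence $r((1-x)s)=r(s)$, i.e.,
$\iota(1-x)=1$.

Finally suppose that $w(x)=w(1-x)=0$. If $\iota(x)$ and $\iota(1-x)$ are
both $\infty$ we are done, so by symmetry let $\iota(x)\neq\infty$. For
$s\in S$, the value $m:=\iota(1-xs)=1-\iota(x)\iota(s)$ is finite, and
it is non-zero since $r(xs)\neq1$. Put $u:=(1-x)s/(1-xs)$, so that
$1-u=(1-s)/(1-xs)$. As $w(u)=(1-a(xs))w(s)\neq0$, the previous cases
apply to $u$ and give $1-\iota(s)=m-\iota(1-x)\iota(s)$. This is the
required identity.

From $1-1/s=-(1-s)/s$ we now get $\iota(-1)=-1$. Writing $x-y$ as
$x(1-y/x)$ or as $-y(1-x/y)$, according to which of $\iota(y/x)$,
$\iota(x/y)$ is finite, we get $\iota(x-y)=\iota(x)-\iota(y)$ whenever
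$\iota(x)$ and $\iota(y)$ are finite. So $\iota$ is a place. $\Box$

\medskip
We return to $\Phi$. By b), we may assume that there is $s\in\wt K$
with $\omega(s)\neq0$ and $\omega(1-s)\notin\{0,\omega(s)\}$. Let
$K'\subseteq\wt K$ be a finite extension of $K(s)$, and let $M'$ be
standard with $\Phi(G_{M'})\subseteq\Gamma_{K'}$. Let $\zeta_n$ be a
primitive $p^n$-th root of unity, and let $K_n$, $l_n$, $M_n$ be obtained
by adjoining $\zeta_n$ to $K'$, $l'$, $M'$. Then
$\Phi(G_{M_n})\subseteq\Gamma_{K_n}$, so we have
$\varphi:K_n^\times\to M_n^\times/p^n$.

Choose a Cohen ring $R_0\subseteq\clO_{M'}$ and a uniformizer $\pi_n$
of $l_n$. Then $\clO_{M_n}=R_0\otimes_WW[\pi_n]$. The different of
$W[\pi_n]$ over $W$ is divisible by that of $W[\zeta_n]$, hence by
$p^{n-1}$. So there is an $R_0$-linear derivation
$d_n:\clO_{M_n}\to\clO_{M_n}/p^{n-1}$ with $d_n\pi_n=1$. For
$f=\pi_n^iu$ with $u$ a unit, put
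$$
\lambda_n(f):=i+\pi_n\,d_nu/u,\qquad
w_n(f):=\big(p^B\partial f/f,\ \lambda_n(f)\big).
$$
Then $w_n$ is a homomorphism
$M_n^\times/p^n\to(\clO_{M_n}/p^{n-1})^2$ with the following properties.

\smallskip
(1) {\it $\det\big(w_n\varphi(g),w_n\varphi(1-g)\big)=0$ for
$g\in K_n\setminus\{0,1\}$.} Indeed, $f\mapsto fw_n(f)$ is the pair of
derivations $(p^B\partial,\pi_nd_n)$ on $\clO_{M_n}$. So for integral $f$
we have $fw_n(f)+(1-f)w_n(1-f)=0$, where $f$ or $1-f$ is a unit. Thus
$\det(w_n(f),w_n(1-f))=0$, and the case of non-integral $f$ follows by
passing to $1/f$. Hence the determinant factors through
$K_2(M_n)/p^n$, where $\{\varphi(g),\varphi(1-g)\}$ vanishes by a).

\smallskip
(2) {\it The valuation of $\lambda_n(\zeta_n)$ is bounded for large
$n$.} Indeed, $d_n$ is $W[\zeta_n]$-linear modulo the ideal
$(d_n\zeta_n,p^{n-1})$. Therefore this ideal contains the different of
$W[\pi_n]$ over $W[\zeta_n]$, which divides the different of
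$\clO_{l'}$ over $W$.

\smallskip
(3) {\it $\lambda_n(\sigma f)=\lambda_n(\sigma\pi_n)\cdot\sigma\lambda_n(f)$
for $\sigma\in G_{M'}$.} This is the chain rule, since
$\sigma\lambda_n\sigma^{-1}$ is the analogue of $\lambda_n$ for the
uniformizer $\sigma\pi_n$.

\smallskip
Fix a non-principal ultrafilter on the positive integers, and let $E$
be the ultraproduct of the fields $K_n$. The sequences tending to $0$
along the ultrafilter form a prime ideal of $\prod_n\clO_{\oli M}$. Let
$\Omega$ be the fraction field of the quotient. We have diagonal
embeddings $K'\subset E$ and $\oli M\subset\Omega$. The maps
$w_n\circ\varphi$ give a homomorphism
$w:E^\times\to\Omega\oplus\Omega$, which by (1) is of the kind
considered above. On $K'^\times$ its first coordinate is $p^B\omega$.
In particular $s\in S$.

\claim2 The element $\zeta:=(\zeta_n)\in E$ lies in $S$, and $w(\zeta)$
is independent of $w(s)$.

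\pfclaim2 The first coordinate of $w(\zeta)$ is zero, and the second
is non-zero by (2). This gives the independence. Suppose that
$\zeta\notin S$. Replacing $\zeta$ by $\zeta^{-1}$ if necessary, we
have $r(\zeta)=0$, i.e., $w(1-\zeta)=0$. The open subgroup
$\chi_M(G_{M'})$ of $\lvZ_p^\times$ contains a negative integer $-m$.
By (3), $w(1-\zeta^{-m})=0$, so $r(\zeta^{-m})=0$. Repeated use of
$(\dag)$ gives $r(s\zeta^m)=0$, and then
$r(s)=r(s\zeta^m)r(\zeta^{-m})=0$, a contradiction. $\Box$

\medskip
Claim 1 now yields a place $\iota$ of $E$. For $g\in K'^\times$ it is
given by
$$
\iota(g)=\frac{\omega(1-g)}{\omega(1-g)-\omega(g)}\ \hbox{ if }
\omega(g)\neq0,\qquad
\iota(g)=\frac{\iota(gs)}{\iota(s)}\ \hbox{ if }\omega(g)=0 .
$$
These formulas do not depend on $K'$, so they describe a place
$\wt K\to\oli M\cup\{\infty\}$. It is $G_M$-equivariant on the elements
with $\omega(g)\neq0$ because $\omega$ is, and hence everywhere. This
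proves i). $\Box$

\pfof{ii)}
Let $L|l$ be arbitrary again, and let $\Phi:G_L\to\Gamma_K$ be a
homomorphism. Let $\Lambda\supseteq\oli l$ be algebraically closed, let
$L_\Lambda$ be the fraction field of $L\otimes_l\Lambda$, and embed
$\oli L$ in $\oli{L_\Lambda}$ over $L\oli l$. We also write $\Phi$ for its
composite with $G_{L_\Lambda}\to G_L$. Assertion ii) is the following:
{\it if a place $\iota:\wt K\to\oli{L_\Lambda}\cup\{\infty\}$ takes a
value outside $\Lambda\cup\{\infty\}$ and defines $\Phi$ on an open
subgroup of $G_{L_\Lambda}$, then it has values in
$\oli L\cup\{\infty\}$, and it is the unique place defining $\Phi$ on
$G_L$.}

\claim3 Any place $\iota':\wt K\to\oli{L_\Lambda}\cup\{\infty\}$ which
defines $\Phi$ on an open subgroup of $G_{L_\Lambda}$ equals $\iota$.

\pfclaim3 Let $\clS$ be the set of $g$ with
$\iota(g)\notin\Lambda\cup\{\infty\}$. Every element of the valuation
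ring of $\iota$ lies in $\clS$ or is a difference of two elements of
$\clS$. By symmetry it is therefore enough to show that
$u':=\iota'(g)$ equals $u:=\iota(g)$ for each $g\in\clS$.

Let $G$ be an open subgroup on which both places define $\Phi$, and
such that $\Phi(G)$ fixes $g$. Then $\Phi(G)$ fixes $\mu_{p^\infty}$, so
each $\Phi(G)$-invariant $h\neq0$ has a Kummer character
$G\to\lvZ_p(1)$. If $\iota(h)\neq0,\infty$, then $\iota$ carries it to
the Kummer character of $\iota(h)$, and likewise for $\iota'$. Hence the
characters of $g$, $1-g$ and $(1-g)/g$ are non-zero, which excludes
$u'=1,0,\infty$. Let $e\in\lvZ_p^\times$ satisfy $\iota'=\iota^e$ on
$\mu_{p^\infty}$. On a normal projective model of the fixed field of
$G$ we get $\dv(u')=e\,\dv(u)$ and $\dv(1-u')=e\,\dv(1-u)$. So $e$ is
rational, and
$$
du'/u'=e\,du/u,\qquad du'/(1-u')=e\,du/(1-u).
$$
Dividing one equation by the other gives $u'=u$. $\Box$

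\medskip
Consider the group of automorphisms of $\oli{L_\Lambda}$ which fix $L$
pointwise and preserve $\Lambda$. It normalizes $G_{L_\Lambda}$. As
$\oli L$ and $\Lambda$ are linearly disjoint over $\oli l$, it maps onto
$G_L$, and the kernel has fixed field $\oli L$. For $\tau$ in this group,
Claim 3 applies to $\tau\circ\iota\circ\Phi(\tau|_{\oli L})^{-1}$. Thus
$\tau\circ\iota=\iota\circ\Phi(\tau|_{\oli L})$ for all $\tau$, and ii)
follows. $\Box$

\pfof{iii)}
Assertion iii) is the following: {\it if $L=l(X)$ for a smooth projective
curve $X$, then $\Phi:G_L\to\Gamma_K$ is defined by a non-constant place
provided that}
\begin{enumerate}
\item[(C1)] {\it $\psi$ is trivial on an open subgroup of $D_{x_0}$ for
some closed point $x_0$;}
\item[(C2)] {\it every open subgroup of $\Phi(\Delta_L)$ contains a
non-rigid closed subgroup.}
\end{enumerate}
Both conditions persist under extension of $l$ and finite extension of
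$L$. By ii) we may therefore assume that $l$ is complete with
algebraically closed residue field, that $\mu_q\subset l$ and
$F\subseteq K$, that $x_0$ is rational, and that $X$ has a semistable
model $\clX$. Let $C$ be the completion of $\oli l$.

Let $\rho$ be the action of $G_L$ on $T$ via $\Phi$. The images of $\rho$
and $\psi$ are torsion-free abelian pro-$p$ groups. So both factor
through $\pi_1(X)$ by c), and $\psi(D_{x_0})=1$. For a character
$\eta:A\to l^\times$ occurring in $T\otimes l$, let $\rho_\eta$ be the
character by which $G_L$ acts on the $\eta$-eigenline. The Weil pairing
gives
$$
\rho_\eta\,\rho_{\eta^{-1}}=\psi\,\chi_L .\leqno{\indent(\ddag)}
$$
Since $q$ is a power of $p$, the characters $\eta$ and $\eta^{-1}$ are
conjugate over $\lvQ_p$. Hence for every non-zero vector of a
$\lvQ_p[A]$-module there is an $\eta$ such that its $\eta$- and
$\eta^{-1}$-components are both non-zero.

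For $P\in Y(\wt K)$, let $L'|L$ be any finite extension such that
$\Phi(G_{L'})$ fixes $P$. Let $l'$ be its field of constants and $X'$ its
smooth projective model.

\claim4 The class $\Phi^*c_P$ lies in $\HH^1(\pi_1(X'),T)$.

\pfclaim4 Otherwise it restricts to a non-zero $D_x$-equivariant
homomorphism $I_x\to T$ for some closed point $x$ of $X'$. Then $D_x$
acts through $\chi_L$ on a non-zero vector of $T$. So
$\rho_\eta=\rho_{\eta^{-1}}=\chi_L$ on $D_x$ for some $\eta$, and
$\psi=\chi_L$ on $D_x$ by $(\ddag)$. But $p$ divides the order of
$\Phi(I_x)$, so $\psi(D_x)$ is finite by c), a contradiction. $\Box$

\claim5 A homomorphism $\pi_1(X)\to\lvZ_p$ which kills $D_{x_0}$ factors
through $\pi_1(\clX)$.

\pfclaim5 Let $t$, $a$, $f$ be the toric rank, the dimension of the
abelian part, and the $p$-rank of the abelian part, of the reduction of
the Jacobian of $X$. The formal group of this Jacobian is a connected
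$p$-divisible group of height $t+2a-f$. The Tate module functor is fully
faithful \cite[Theorem 4]{Ta}, so the Tate module of this group has no
non-zero $G_l$-homomorphism to $\lvZ_p$. Hence
$\HH^1(X_{\oli l},\lvZ_p)^{G_l}$ has rank at most
$2(t+a)-(t+2a-f)=t+f$. This is the rank of $\HH^1(\clX,\lvZ_p)$, and
$\pi_1(X_{\oli l})\to\pi_1(\clX)$ is onto. So the given homomorphism agrees
on $\pi_1(X_{\oli l})$ with one which factors through $\pi_1(\clX)$.
Both kill $D_{x_0}$, because $\clO_l$ is strictly henselian. Hence they
are equal. $\Box$

\medskip
Thus $\psi$ factors through $\pi_1(\clX)$. Moreover $\rho=\rho_0\theta$,
where $\rho_0$ is the representation of $G_l$ obtained at $x_0$, and
$\theta$ factors through $\pi_1(\clX)$. Regard $(T,\theta)$ as a local
system on $\clX$. Tensoring it with $(\clO_\clX/p^n,d)$ and passing to the
limit gives a vector bundle with connection on the formal completion of
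$\clX$. Let $(\clT,\nabla)$ be its generic fibre. Under $A$ it decomposes
into line bundles $\clL_\eta$ on $X$ with connection.

On the pro-\'etale site we have
$(T,\theta)\otimes\wh\clO=\clT\otimes\wh\clO$. The comparison theorem
$\HH^1(X'_C,T)\otimes C=\HH^1(X'_C,T\otimes\wh\clO)$
\cite[Theorem 5.1 and proof of Theorem 8.4]{S1}, and the isomorphism
$R^1\nu_*\wh\clO(1)=\Omega^1$ for the projection $\nu$ to the \'etale
site \cite[Proposition 3.23]{S2}, give the functorial exact sequence
$$
0\to\HH^1(X'_C,\clT)\to\HH^1(X'_C,T)\otimes C
\xrightarrow{\ \HT\ }\HH^0(X'_C,\Omega^1\otimes\clT)(-1)\to0 .
$$
It is $A$-equivariant, and it is $G_{l'}$-equivariant once the outer
terms are twisted by $\rho_0$. We fix a generator of $\lvZ_p(1)$ in order
to drop the twist on the right, and to apply $\delta$ to classes with
values in $T$. Put
$$
\beta_P:=\HT(\Phi^*c_P)\in\HH^0(X'_C,\Omega^1\otimes\clT).
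$$

\claim6 There is a point $P\in Y(\wt K)$ with $\beta_P\neq0$.

\pfclaim6 By (C2) and d), there are $P$ and an element of $\Delta_{L'}$
which acts trivially on $T$, and on which $\Phi^*c_P$ is non-zero. So the
image $c$ of $\Phi^*c_P$ in $\HH^1(X'_C,T)\otimes\lvQ_p$ is non-zero. It
is $G_{l'}$-invariant. Choose $\eta$ such that the components $c_\eta$
and $c_{\eta^{-1}}$ are non-zero. If $\beta_P=0$, then $c_\eta$ is an
invariant vector of $\HH^1(X',\clL_\eta)\otimes_{l'}C(\rho_{0,\eta})$. So
$C(\rho_{0,\eta})$ has non-zero $G_{l'}$-invariants, and likewise
$C(\rho_{0,\eta^{-1}})$. By $(\ddag)$ the product of the two characters
is cyclotomic. This contradicts Tate's theorem $C(1)^{G_{l'}}=0$
\cite[\S3.3]{Ta}. $\Box$

\medskip
Choose a smooth closed point of the special fibre of $\clX$, and
$z\in L$ such that the complete local ring there is $\clO_l[[pz]]$. This
ring lies in $\clO_M$, with $M$ as in i). So $L\subset M$, and we extend
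this to an $\oli l$-embedding $\oli L\subset\oli M$. The characters
$\psi$ and $\theta$ are trivial on $G_M$. In particular i) applies to the
restriction of $\Phi$ to $G_M$. On the residue disc of the chosen point,
$\clT=T\otimes\clO$ with $T$ horizontal. The inclusion
$C\oli L\subset\mathbf M$ determines a point of type~2 on each $X'_C$,
lying over this disc. Evaluating a rational section $\beta$ of
$\Omega^1\otimes\clT$ at this point and contracting with $\partial$ gives
$\beta(\partial)\in T\otimes\mathbf M$, which is non-zero if
$\beta\neq0$.

We need the local description of $\HT$. Let $Z$ be a smooth rigid curve
over $C$ and $\xi$ a point of type~2. If $c\in\HH^1(Z,\lvZ_p(1))$ is
represented modulo $p^n$ at $\xi$ by $f_n$, then $\HT(c)=\lim df_n/f_n$ at
$\xi$. To see this, take an affinoid $U\subseteq Z$ with Shilov point
$\xi$ and with a formal model \'etale over the formal torus, with
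coordinate $t$. The map $\HT$ sends the Kummer class of a unit $f$ to
$df/f$ \cite[Lemma 3.24]{S2}. For each formal open affinoid
$U'\subseteq U$, the computation in the toric tower \cite[\S5]{S1} shows
that $\HH^1(U',\wh\clO^+(1))$ modulo torsion is almost generated over
$\clO^+(U')$ by the Kummer class of $t$. Hence
$\HT\big(\HH^1(U',\lvZ_p(1))\big)$ is bounded at $\xi$, uniformly in
$U'$. For each $n$ there is a $U'$ on which $c$ is the Kummer class of a
unit plus $p^n$ times another class, and the description follows. In
particular, for standard $M'\supseteq L'$,
$$
\beta_P(\partial)=\delta\big(\Phi^*c_P|_{\Delta_{M'}}\big).
\leqno{\indent(*)}
$$

\claim7 The restriction of $\Phi$ to $G_M$ is defined by a place
$\iota:\wt K\to\oli M\cup\{\infty\}$.

\pfclaim7 If not, then by i) the map $\omega$ vanishes on the units of a
valuation $v$ of $\wt K$. Take $P$ as in Claim 6, and put
$K_\infty:=K(P,J[p^\infty])$. This field is fixed by $\Phi(\Delta_{M'})$,
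so $\omega(K_\infty^\times)\subseteq p^{-B}\clO_{\mathbf M}$. Let
$\lambda:T\to\lvZ_p(1)$ be linear. Modulo $p^n$, the restriction of
$\lambda\circ c_P$ to $\Gamma_{K_\infty}$ is the Kummer class of some
$h_n\in K_\infty^\times$.

After a finite extension of $K_\infty$, independent of $n$, the variety
$J$ extends to an abelian scheme $\mathcal J$ over the valuation ring of
a prolongation of $v$. Then $P$ extends to a section. The reduction of
$\lambda$ modulo $p^n$ is a torsion point of the dual abelian variety,
so it extends to a homomorphism $\mathcal J[p^n]\to\mu_{p^n}$. Thus the
$\mu_{p^n}$-torsor given by $h_n$ extends over the valuation ring, and
$h_n$ becomes a unit times a $p^n$-th power. Hence
$m\,v(h_n)\in p^nv(K_\infty^\times)$ for a fixed integer $m>0$, and
$\omega(h_n)\to0$. By $(*)$, we get
$\lambda(\beta_P(\partial))=\lim\omega(h_n)=0$ for all $\lambda$,
contradicting $\beta_P\neq0$. $\Box$

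\claim8 The place $\iota$ has values in $C\oli L\cup\{\infty\}$, not all
in $C\cup\{\infty\}$, and it defines $\Phi$ on $\Delta_L$.

\pfclaim8 We use $\iota$ to identify $T$ and $A$ with their counterparts
over $\oli l$. Let $c_Y\in\HH^1(Y_{\oli l},T)$ be the class of the
pull-backs of multiplication by $p^n$, $n\geq1$. It is the canonical
isomorphism $\HH_1(Y_{\oli l},\lvZ_p)\to T$. The Hodge--Tate map of $Y$ is
surjective and $A$-equivariant. Hence
$\HT(c_Y)=\sum\alpha_{ij}\otimes e_{ij}$, where the
$e_{ij}\in T\otimes C$ are non-zero eigenvectors for distinct characters
$\eta_{ij}$.

Let $g\in\wt K$, and let $P\in Y(\wt K)$ lie over $t=g$. On $\Delta_{M'}$,
the class $\Phi^*c_P$ is the pull-back of $c_Y$ along
$\iota(P)\in Y(M')$. If $\iota(g)\in\oli l\cup\{\infty\}$, this pull-back
is zero, and so $\beta_P=0$ by $(*)$. Otherwise write
$\iota(P)=(u_1,u_2)$, so that $\partial u_1\neq0$. The closure of
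$l(u_1,u_2)$ in $M'$ is discretely valued and not finite over $l$, so
its residue field is larger than that of $l$. Thus $\iota(P)$ gives a
point of type~2 on $Y_C$. The local description of $\HT$ at this point,
together with $(*)$, yields
$$
\beta_P(\partial)=\sum_{i,j}u_1^{i-1}u_2^{j-q}\,\partial u_1\cdot e_{ij}\neq0 .
$$
So the set $\clS$ of $g$ with $\iota(g)\notin\oli l\cup\{\infty\}$ is
the set of $g$ with $\beta_P\neq0$. It is non-empty by Claim 6, since the
points of $Y$ over $t=\infty$ also have $\beta_P=0$.

For $g\in\clS$, let $\beta_{ij}$ be the $\eta_{ij}$-component of
$\beta_P$. As $q\geq4$, we may form $s_1:=\beta_{21}/\beta_{11}$ and
$s_2:=\beta_{12}/\beta_{11}$. These are non-zero rational sections of
line bundles with connection, so $\gamma_k:=\nabla s_k/s_k$ is a rational
differential on $X'_C$ for $k=1,2$. The $e_{ij}$ are horizontal, whence
$\gamma_k(\partial)=\partial u_k/u_k$. Differentiating $u_1^q+u_2^q=1$ now
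gives
$$
\iota(g)=u_1^q=\frac{\gamma_2}{\gamma_2-\gamma_1}\in C\oli L,
$$
and $\iota(g)\notin C$ because $\partial\iota(g)\neq0$.

The right-hand side is constructed from $\Phi^*c_P$ and from objects on
$X_C$ alone. An element $\sigma\in\Delta_L$ gives an isomorphism of covers
of $X_C$ which carries $\Phi^*c_P$ to $\Phi^*c_{\Phi(\sigma)P}$. By
functoriality of $\HT$, the set $\clS$ is stable under $\Phi(\sigma)$, and
$\iota(\Phi(\sigma)g)=\sigma\iota(g)$ for $g\in\clS$. Since $\clS$
generates the valuation ring of $\iota$ additively, the claim follows.
$\Box$

\medskip
Assertion iii) follows from Claim 8 and from ii) with $\Lambda=C$. $\Box$

\pfof{iv)}
The uniqueness statements are contained in ii). For existence, we first
reduce to curves. Any finite quotient of $\Phi(\Delta_L)$ is of the form
$\Gal(L'|L\oli l)$. Let $t_1,\dots,t_d$ be a transcendence basis of
$L|l$. After a general $l$-linear change of the $t_i$, Bertini's
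irreducibility theorem shows that $\oli l(t_1,\dots,t_{d-1})$ is
algebraically closed in $L'$. Then $L$ is a regular function field in
one variable over the admissible field $l_1:=l(t_1,\dots,t_{d-1})$, and
$\ker(G_L\to G_{l_1})$ still maps onto the given quotient. We choose the
quotient to be non-trivial for Theorem~\ref{main}, and to have
non-abelian Sylow $p$-subgroups for Theorem~\ref{places}. So in both
cases we may assume $L=l(X)$. Put $N:=\Phi(\Delta_L)$.

\claim9 Under the hypotheses of Theorem~\ref{main}, conditions (C1) and
(C2) hold, and any place defining $\Phi$ is an embedding.

\pfclaim9 The fixed field $K'$ of $\Phi(G_L)$ is finite over $K$, hence
Hilbertian, and $N$ is a non-trivial normal subgroup of $\Gamma_{K'}$. By
Weissauer's theorem \cite[Theorem 13.9.1]{FJ}, every proper open
subgroup of $N$ has a Hilbertian fixed field. Since $\wt K$ is not
Hilbertian, $N$ is infinite. Hilbert irreducibility for the cover given by
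$t^{1/p}$ and $(1-t)^{1/p}$ now shows (C2).

To prove (C1) we may pass to finite extensions of $K$ and $L$. So assume
that $\mu_q\subset K$ and that the fixed field $E$ of $N$ is Hilbertian.
Then ${\rm Hom}(N,\mu_p)=E^\times\!/p$ is infinite, while
$\HH^1(X_{\oli l},\mu_p)$ is finite. Hence $p$ divides the order of some
$\Phi(I_x)$, and c) gives (C1).

Suppose that a place $\iota$ defining $\Phi$ is not an embedding. Then
$\iota(a)=0$ for some $a\in K'^\times$. As $K'$ is Hilbertian, there is
$t\in K'^\times$ such that neither $1+at$ nor $1+a/t$ is a $p$-th power in
$K'$. One of the two has value $1$ under $\iota$. It has exactly one
$p$-th root in $\wt K$ with value $1$, and this root is fixed by
$\Phi(G_L)$, a contradiction. $\Box$

\claim{10} If $\chi_K\circ\Phi=\chi_L$ and a Sylow $p$-subgroup $\Sigma$
of $N$ is non-abelian, then (C1) and (C2) hold.

\pfclaim{10} Condition (C1) is clear. For (C2) we use a standard
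argument, cf.\ \cite{W}. The group $\Sigma$ fixes $\mu_{p^\infty}$, so
by Kummer theory all its closed subgroups have torsion-free
abelianization.

First, $\Sigma$ has no abelian open subgroup. Otherwise some non-abelian
open subgroup has an abelian normal subgroup $U$ of index $p$. Let
$\sigma$ be an element of that subgroup outside $U$. Then
$U_0:=(\sigma-1)U$ is non-zero, torsion-free, and killed by
$1+\sigma+\dots+\sigma^{p-1}$. Hence $U_0$ meets
$\oli{\langle\sigma\rangle}$ trivially. The abelianization of
$U_0\rtimes\oli{\langle\sigma\rangle}$ then contains $U_0/(\sigma-1)U_0$,
which is non-zero and killed by $p$, a contradiction.

It remains to see that a closed subgroup $\Sigma'\subseteq\Sigma$ which
fails to be non-rigid is abelian. Let $E$ be its fixed field. All pairs
$g,1-g$ are dependent in $E^\times\!/p$, and $-1$ is a $p$-th power, so
$K_2(E)/p=\bigwedge^2(E^\times\!/p)$. By a), the inflation map
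$$
\HH^2(\Sigma'^{\,\rm ab},\lvF_p)={\textstyle\bigwedge^2}\HH^1(\Sigma',\lvF_p)
\to\HH^2(\Sigma',\lvF_p)
$$
is injective. The five-term sequence gives
$\HH^1([\Sigma',\Sigma'],\lvF_p)^{\Sigma'}=0$, so
$[\Sigma',\Sigma']=1$. $\Box$

\medskip
By iii), Claims 9 and 10 give Theorem~\ref{main} and the sufficiency in
Theorem~\ref{places}. Conversely, let $L|l$ be arbitrary, and let $\Phi$
be defined by a place $\iota$ with a finite value $u\notin\oli l$. Then
$\chi_K\circ\Phi=\chi_L$, since $\iota$ is bijective on
$\mu_{p^\infty}$. The image of $\iota$ contains all $p$-power roots $u'$
of $u$, and all $p$-power roots of the elements $1-u'$. These generate an
extension of $\oli l(u)$ with Galois group
$\lvZ_p[[\lvZ_p]]\rtimes\lvZ_p$, which has no abelian open subgroup. The
action of the stabilizer of $u$ in $\Delta_L$ on this extension has open
image and factors through $\Phi$. So $\Phi(\Delta_L)$ has a non-abelian
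pro-$p$ subquotient, and its Sylow $p$-subgroups are non-abelian. Both
theorems are proved. $\Box$

\section{Proof of the Corollaries, and a counterexample}

\noindent\textbf{Proof of Corollary \ref{padic}: }
Let $l$ be the algebraic closure of $\lvQ_p$ in $L$. The group
$\HH^1(\,\cdot\,,\lvF_p)$ is finite for every open subgroup of $G_l$, and
infinite for every open subgroup of $\Gamma_{K(\mu_p)}$. So an open
homomorphism $\Gal(\wt L|L)\to\Gamma_K$ cannot kill the image of
$\Delta_L$. By Theorem~\ref{main} it is defined by a unique embedding,
which by equivariance maps $\wt K$ into $\wt L$ and $K$ into $L$.

Conversely, consider an embedding $K\hra L$. The group $1+p\lvZ_p$ is
divisible by all primes other than $p$, and $L^\times\!/l^\times$ is free.
So $1+p\lvZ_p$ is mapped into the units of $l$. Hence the embedding is
continuous on $\lvQ_p$, and is the identity there. Thus $L$ is finitely
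generated over the image of $K$, and any prolongation $\wt K\hra\wt L$
defines an open homomorphism. $\Box$

\pfof{Corollary \ref{relative}}
An open $G_k$-homomorphism maps $\Delta_L$ onto an open subgroup of the
infinite group $\ker(\Pi_K\to G_k)$. By Theorem~\ref{main} it is defined
by a unique embedding $\iota:\wt K\hra\wt L$. The field $\iota(\oli k)$ is
fixed by $\Delta_L$ and has divisible multiplicative group, so it lies in
$\oli k$. Moreover $\iota|_{\oli k}$ commutes with $G_k$. Let $\iota$ act
on $\mu_{p^\infty}$ by $e\in\lvZ_p^\times$. For $a\in\oli k^\times$, the
element $\iota(a)$ lies in $k(a)$, and its Kummer class there is $e$
times that of $a$. Taking $a=p$ gives $e=1$. So $\iota(a)/a$ is a
$p^n$-th power in $k(a)$ for all $n$.

Now let $a$ have positive value for a discrete valuation of $k(a)$ with
residue characteristic $p$. Then so does $\iota(a)$. Hence
$(1+\iota(a))/(1+a)$ is a principal unit which is a $p^n$-th power for
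all $n$, and so equals $1$. Since $p^ma$ has positive value for any $a$
and large $m$, the map $\iota$ is the identity on $\oli k$. $\Box$

\begin{prop}\label{counter}
Let $k\supset\mu_p$ be a complete discretely valued field of residue
characteristic different from $p$, and let $K=k(t)$. Then $G_K(p)$ has an
automorphism over $G_k(p)$ which is not defined by a field embedding.
\end{prop}

\noindent\textbf{Proof: }
Let $\pi$ be a uniformizer of $k$. Let $K_1$ and $K_2$ be the fraction
fields of $\clO_k[[t]]$ and of the $\pi$-adic completion of
$\clO_k[t^{-1}]$, and let $K_0\supset K_1,K_2$ be the $\pi$-adic
completion of $K_1$. By the van Kampen theorem of \cite[\S3.2]{H+}, the
group $G_K$ is the pushout of $G_{K_1}$ and $G_{K_2}$ over $G_{K_0}$. The
same then holds for the maximal pro-$p$ quotients, among pro-$p$ groups.

The automorphism $\gamma:t\mapsto(1+\pi)t$ of $K_0$ preserves $K_1$,
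fixes $k$, and is trivial on the residue field. The maximal pro-$p$
extension of $K_0$ is generated by its unramified part and the $p$-power
roots of $\pi$. Extend $\gamma$ so that it fixes these roots and is
trivial on the residue field. It then commutes with $G_{K_0}(p)$.
Therefore $\sigma\mapsto\gamma^{-1}\sigma\gamma$ on $G_{K_1}(p)$ and the
identity of $G_{K_2}(p)$ glue to an automorphism $\Phi$ of $G_K(p)$ over
$G_k(p)$.

For $a\in k$, the pull-back under $\Phi$ of the Kummer class of $t-a$ is
the class of $(1+\pi)t-a$ over $K_1$, and of $t-a$ over $K_2$. So its
divisor is $[a']-[\infty]$, where $a'=a/(1+\pi)$ if $|a|<1$, and $a'=a$
otherwise. Suppose that an embedding $\iota$ defines $\Phi$. Then
$\iota(k)\subseteq k$, and
$\dv\,\iota(t-a)=e\,([a']-[\infty])$ for a fixed integer $e\neq0$. The
cases $a=0$ and $a=1$ give $e=1$ and $\iota(t)=t$. Hence $\iota(a)=a'$
for all $a$, and $\iota(\pi)\iota(\pi^{-1})\neq1$, which is absurd.
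$\Box$

\end{document}
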